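\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uu}{\mathbf u}
\newcommand{\KK}{\mathcal K}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\MV}{\operatorname{MV}}

\title{Triangles and ellipses are extremal in Sylvester's problem\\ for every number of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_n(K)$ be the probability that $n$ independent uniform points of a convex body $K$ are in convex position. Blaschke proved in 1917 that, in the plane, $P_4$ is smallest for triangles and largest for ellipses. Marckert and Rahmani proved the same for $P_5$ and conjectured it for all $n$. We prove their conjecture and show that there are no other extremal bodies. The upper bound holds in every dimension $d\geq2$: for all $n\geq d+2$, the maximizers of $P_n$ are exactly the ellipsoids. This extends Groemer's theorem for $n=d+2$. For the lower bound we use Blaschke's shaking, the analogue of the switch that Fourier and Goel used for face numbers of poset polytopes. When every vertical chord $[L,U]$ of a planar body is replaced by $[0,U-L]$, the loss in $P_n$ is bounded below by a sum of nonnegative local terms, each recording the interaction of two families of walls. The upper bound comes from a mixed volume formula for the same splitting into a floor and a roof.
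\end{abstract}

{\small\noindent\textit{Keywords:} Sylvester's problem, convex position, random polytope, shaking, Steiner symmetrization, mixed volume.\par}

\section{Introduction}\label{sec:intro}
This paper settles the planar extremal problem of Sylvester for any number of points (Conjecture~\ref{conj:MR}). A \emph{convex body} in $\R^d$ is a compact convex set with nonempty interior. Points are in \emph{convex position} if each of them is a vertex of their convex hull. We write $P_n(K)$ for the probability that $n$ independent uniform points of a convex body $K$ are in convex position. It is invariant under invertible affine maps, and it equals $1$ for $n\leq d+1$.

\begin{conjecture}[Marckert and Rahmani \cite{MR}]\label{conj:MR}
Let $\triangle$ be a triangle and $\bigcirc$ a disk. Then
$P_n(\triangle)\leq P_n(K)\leq P_n(\bigcirc)$
for every planar convex body $K$ and every $n$.
\end{conjecture}

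The case $n=4$ is Blaschke's solution of Sylvester's four-point problem \cite{Blaschke}, and the case $n=5$ is the main theorem of \cite{MR}. Valtr \cite{Valtr} computed $P_n(\triangle)$, and Marckert \cite{Marckert} gave a recursion for $P_n(\bigcirc)$. B\'ar\'any \cite{Barany} found the limit of $n^2P_n(K)^{1/n}$ for each planar $K$, which determines $P_n(K)$ up to a factor $e^{o(n)}$. In $\R^d$, Groemer \cite{Groemer} proved that ellipsoids maximize $P_{d+2}$. The proofs of Blaschke and Groemer use that $1-P_{d+2}$ is proportional to the expected relative volume of a random simplex, and this reduction is special to $n=d+2$. We prove the following.

\begin{theorem}\label{thm:resolution}
\begin{enumerate}
\item[(a)] For every $n\geq4$ and every planar convex body $K$,
\[
P_n(K)\geq P_n(\triangle)=\frac{2^n(3n-3)!}{((n-1)!)^3\,(2n)!},
\]
with equality if and only if $K$ is a triangle.
\item[(b)] For every $d\geq2$, every $n\geq d+2$ and every convex body $K\subseteq\R^d$, the probability $P_n(K)$ is at most its value for a ball, with equality if and only if $K$ is an ellipsoid.
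\end{enumerate}
In particular, Conjecture~\ref{conj:MR} is true.
\end{theorem}

The value in (a) is Valtr's. Table~\ref{tab:compare} sets the theorem beside the best earlier results that we know of. We make no claim about the minimizers for $d\geq3$.

\begin{table}[htb]
\centering\small
\caption{The new results and their predecessors.}\label{tab:compare}
\vspace{2pt}
\begin{tabular}{@{}p{0.52\textwidth}@{\hspace{0.04\textwidth}}p{0.44\textwidth}@{}}
\toprule
This paper & Known before\\
\midrule
In the plane, triangles are the only minimizers of $P_n$, for all $n\geq4$.
& Triangles minimize $P_4$ \cite{Blaschke} and $P_5$ \cite{MR}.\\
\addlinespace
In the plane, ellipses are the only maximizers of $P_n$, for all $n\geq4$.
& Ellipses maximize $P_4$ \cite{Blaschke} and $P_5$ \cite{MR}.\\
\addlinespace
For $d\geq3$, ellipsoids are the only maximizers of $P_n$, for all $n\geq d+2$.
& The case $n=d+2$ \cite{Groemer}.\\
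\bottomrule
\end{tabular}
\end{table}

\paragraph{Outline of the proof.}
Our proof of (a) has a parallel in the work of Fourier \cite{Fourier} and Goel \cite{Goel} on the Hibi--Li conjecture. There a polytope lies between a floor $L$ and a roof $U$ over a base, and a \emph{switch} replaces the fibres $[L,U]$ by $[0,U-L]$. Fourier shows that the change of the face numbers is nonnegative. Goel writes it as a sum of local terms, governed by the walls of $L$ and the walls of $U$, and obtains a quantitative gap from a place where both kinds of walls occur.

For convex bodies the switch is Blaschke's shaking, and we study its effect on $P_n$. Fix the abscissas of the random points. A convex polygon colours each inner abscissa according to whether its vertex is on the upper or the lower chain. We expand first in the curvature of $U$ and then in that of $L$. Each expansion has nonnegative coefficients and leaves behind a set of abscissas whose colour is forced; these are our walls (Lemma~\ref{lem:expand}). The two families of walls have opposite colours before the switch and the same colour after it. The corresponding local term is nonnegative by total positivity (Lemma~\ref{lem:local}). A single further term gives a gap whenever neither $L$ nor $U$ is affine (Theorem~\ref{thm:switch}).

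For (b), we show that the sum over all colourings is a mixed volume (Lemma~\ref{lem:mixed}). This makes the conditional probability of convex position a log-concave function of $(L,U)$, so Steiner symmetrization cannot decrease it.

\paragraph{Sources of the ideas.}
Conditioning on the abscissas, shaking and symmetrizing are Blaschke's tools; see also \cite{CCG}. Marckert and Rahmani \cite{MR} split the polygon into two chains, showed that the conditional volume is a polynomial, and proposed this as a route to their conjecture. Our formula \eqref{eq:V} is a form of theirs. The operator $D_a$ of Section~\ref{subsec:chains} is one step of the growth model of Diaconis and Fulton \cite{DF}, which Petrov \cite{Petrov} related to mixed Eulerian numbers. The exchange of colours in Section~\ref{subsec:sum} and the pairs in Lemma~\ref{lem:pairs} were suggested by the correlation inequalities of Reimer \cite{Reimer} and of van den Berg and Jonasson \cite{BJ}. For anti-blocking polytopes, the sum in Lemma~\ref{lem:mixed} occurs in \cite{CFS}. Apart from Valtr's formula, the results that we use without proof are the classical ones listed in Section~\ref{sec:defs}.

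\section{Preliminaries}\label{sec:defs}
\paragraph{Notation.}
We put $x_+=\max(x,0)$. For finite sets $S\subseteq I$, let $\pi_S\colon\R^I\to\R^S$ be the coordinate projection. The volume of a subset of $\R^S$ is its $|S|$-dimensional Lebesgue measure, and the point $\R^\varnothing$ has volume $1$. Points of $\R^k$ are in \emph{general position} if no $k+1$ of them lie on a hyperplane.

\paragraph{Extremal bodies.}
The function $P_n$ is continuous for the Hausdorff metric on convex bodies. By John's theorem, every convex body has an affine image lying between the unit ball and its $d$-fold dilate. By Blaschke's selection theorem, $P_n$ therefore attains its minimum and its maximum. For both theorems see \cite{Schneider}.

\paragraph{Classical results.} We need the following five facts.
\begin{enumerate}
\item[(F1)] \emph{The general Brunn--Minkowski theorem} \cite[Section~7.4]{Schneider}. Let $1\leq m\leq k$, and fix nonempty compact convex sets $Z_1,\ldots,Z_{k-m}\subseteq\R^k$. The $m$-th root of the mixed volume $\MV(C[m],Z_1,\ldots,Z_{k-m})$ is concave under Minkowski combinations of nonempty compact convex sets $C$.
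\item[(F2)] \emph{Pr\'ekopa's theorem} \cite{Prekopa}. If $f(\tau,y)$ is log-concave, then so is $\tau\mapsto\int f(\tau,y)\,dy$.
\item[(F3)] \emph{The theorem of Bertrand and Brunn} (see \cite[Chapter~2]{MMO}). If, for every direction, the midpoints of the chords of that direction through $\inter K$ lie on a hyperplane, then the convex body $K$ is an ellipsoid.
\item[(F4)] \emph{Differentiation of measures} \cite[Chapter~2]{Mattila}. Let $m_+$ and $m_-$ be mutually singular Radon measures on an open interval. For $m_+$-almost every $x$, the intervals $I_\rho=[x-\rho,x+\rho]$ satisfy $m_+(I_\rho)>0$ and $m_-(I_\rho)/m_+(I_\rho)\to0$ as $\rho\to0$.
\item[(F5)] \emph{Total positivity} \cite{Karlin}. Positive log-concave sequences on $\Z$ are closed under products, shifts, and the map $f(i)\mapsto f(i)+f(i+1)$. By the Cauchy--Binet formula, a product of matrices with nonnegative $2\times2$ minors has nonnegative $2\times2$ minors.
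\end{enumerate}

\section{Floors, roofs and switches}\label{sec:switch}
\paragraph{The two operations.}
Let $n\geq d+2$. Choose a vertical direction and write
\[
K=\{(u,z):u\in B,\ L(u)\leq z\leq U(u)\},
\]
with \emph{base} $B\subseteq\R^{d-1}$, convex \emph{floor} $L$ and concave \emph{roof} $U$. Put $w=U-L$. The \emph{switch} $K^{\downarrow}$ has the same base and the fibres $[0,w]$. The \emph{Steiner symmetral} $K^{\mathrm s}$ has the fibres $[-w/2,w/2]$. Both are convex bodies with the same volume as $K$.

\paragraph{Conditioning on the base points.}
Let $\uu=(u_1,\ldots,u_n)$ consist of points of $\inter B$ in general position. Let $V_\uu(K)$ be the volume of the set of $z\in\prod_i[L(u_i),U(u_i)]$ for which the points $(u_i,z_i)$ are in convex position. Then
\begin{equation}\label{eq:fubini}
P_n(K)=\vol(K)^{-n}\int_{B^n}V_\uu(K)\,d\uu .
\end{equation}
For almost every $z$ the points $(u_i,z_i)$ are in general position, and then a small perturbation does not change whether they are in convex position. By dominated convergence, $V_\uu(K)$ is continuous in $\uu$.

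\paragraph{Upper and lower vertices.}
Let $O$ be the set of indices of the vertices of $\conv(\uu)$, and let $I$ be the set of the other indices. By general position, $u_i\in\inter\conv(\uu)$ for $i\in I$. Fix $y\in\prod_{i\in O}[L(u_i),U(u_i)]$. Let $A(y,U)\subseteq\R^I$ be the set of vectors $(\varphi(u_i))_{i\in I}$, where $\varphi$ is a concave function on $\conv(\uu)$ with $\varphi\leq U$ and $\varphi(u_i)=y_i$ for $i\in O$. Define $A'(y,L)$ likewise, using convex functions $\psi\geq L$. These sets are convex. They are also nonempty and compact, because $\varphi$ can be taken to be the upper boundary of the convex hull of the prescribed points, and $\psi$ the lower boundary. For nonempty compact convex sets $A,A'\subseteq\R^I$, put
\[
\Gamma(A,A')=\sum_{S\subseteq I}\vol(\pi_SA)\,\vol(\pi_{I\setminus S}A').
\]

\begin{lemma}\label{lem:split}
We have $V_\uu(K)=\int\Gamma\bigl(A(y,U),A'(y,L)\bigr)\,dy$, where $y$ runs over $\prod_{i\in O}[L(u_i),U(u_i)]$.
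\end{lemma}
\begin{proof}
We may assume that the points $(u_i,z_i)$ are in general position. Put $y=\pi_Oz$. The points with $i\in O$ are vertices of the convex hull. A point with $i\in I$ is a vertex exactly when it lies on the upper or the lower boundary of the hull, and it cannot lie on both.

Suppose that the points lie in $K$ and are in convex position, and let $S\subseteq I$ index those on the upper boundary. The two boundaries show that $\pi_Sz\in\pi_SA(y,U)$ and $\pi_{I\setminus S}z\in\pi_{I\setminus S}A'(y,L)$. Conversely, let $\varphi$ and $\psi$ witness these two memberships for some $S$. The concave function $\varphi-\psi$ vanishes at the vertices of $\conv(\uu)$, so $L\leq\psi\leq\varphi\leq U$. Hence all the points lie in $K$, between the graphs of $\psi$ and $\varphi$. Those indexed by $S$ are on the upper boundary of the hull, and those indexed by $I\setminus S$ are on the lower one. Summing over $S$ gives the formula.
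\end{proof}

\paragraph{The planar case.}
Let $d=2$. An affine change of the abscissa and a vertical shear do not change $V_\uu$. So we may assume that the smallest abscissa is $0$, the largest is $1$, and $L(0)=L(1)=0$. The other $n-2$ abscissas form a set $X\subseteq(0,1)$, whose elements we call \emph{sites}. Put
\[
w_0=U(0),\qquad w_1=U(1),\qquad \bar w(x)=w_0(1-x)+w_1x,\qquad a=U-\bar w,\qquad b=-L .
\]
Then $w_0,w_1>0$. The functions $a$ and $b$ are concave on $[0,1]$ and vanish at $0$ and $1$; we call such functions \emph{arches}. The switch replaces $(a,b)$ by $(a+b,0)$, and Steiner symmetrization replaces it by $(\frac{a+b}2,\frac{a+b}2)$. Neither changes $w_0$ or $w_1$.

For a finite multiset $S$ in $[0,1]$, let $J(S)$ be the product of the $|S|+1$ gaps in the increasing list formed by $0$, the elements of $S$, and $1$. Thus $J(S)=0$ exactly when this list has a repetition. Inside $J$, the sign $+$ denotes union of multisets.

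Let $g_t(x)=\min(t,x)-tx$. For $S\subseteq X$, the arches that are affine between consecutive points of $S\cup\{0,1\}$ are the sums $\sum_{t\in S}\kappa_tg_t$ with $\kappa_t\geq0$. We have $\det(g_t(s))_{s,t\in S}=J(S)$. Indeed, if $t'<t$ are the two largest elements of $S$, then $g_t-\frac{1-t}{1-t'}g_{t'}$ vanishes on $S\setminus\{t\}$ and equals $\frac{(t-t')(1-t)}{1-t'}$ at $t$, and the claim follows by induction. For a nonnegative concave function $c$ on $[0,1]$, put
\[
p_S(c)=\vol\Bigl\{\kappa\in\R_{\geq0}^S:\ \sum_{t\in S}\kappa_tg_t\leq c\Bigr\}.
\]
By concavity it suffices to impose the inequality on $S$, so $p_S(c)$ depends only on $c|_S$.

Let $\ell'$ be the affine function whose graph joins the leftmost and the rightmost random point, and let $\ell=\bar w-\ell'$. Measuring heights from this graph, we obtain from Lemma~\ref{lem:split} that $V_\uu(K)$ equals
\begin{equation}\label{eq:V}
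V(a,b)=\sum_{R\sqcup Q=X}J(R)J(Q)\int p_R(a+\ell)\,p_Q(b+\ell')\,d\ell .
\end{equation}
Here and below, $\int d\ell$ is the integral over $(\ell(0),\ell(1))\in[0,w_0]\times[0,w_1]$. It is invariant under exchanging $\ell$ and $\ell'$, so $V(a,b)=V(b,a)$. We call an ordered partition $R\sqcup Q$ a \emph{colouring}.

\begin{example}\label{ex:four}
Let $X=\{s<t\}$, $\theta_s=\frac{1-t}{1-s}$ and $\theta_t=\frac st$. Then
$J(X)p_X(c)=c(s)c(t)-\frac12\theta_sc(s)^2-\frac12\theta_tc(t)^2$, and \eqref{eq:V} gives
\[
V(a,b)-V(a+b,0)=w_0w_1\bigl(\theta_s\,a(s)b(s)+\theta_t\,a(t)b(t)\bigr)\geq0 .
\]
This recovers Blaschke's shaking inequality for four points.
\end{example}

\section{The lower bound}\label{sec:lower}
On $X$, an arch $a$ agrees with a unique sum $\sum_{z\in X}\mu_z(a)g_z$, and $\mu_z(a)\geq0$. Put $|a|=\sum_z\mu_z(a)$.

\begin{theorem}\label{thm:switch}
Let $|X|\geq2$ and $w_0,w_1>0$. There is a constant $C>0$, depending only on $X$, $w_0$ and $w_1$, such that all arches $a,b$ satisfy
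\[
V(a,b)-V(a+b,0)\geq C\,|a|\,|b| .
\]
\end{theorem}

Section~\ref{subsec:chains} expresses the effect of an arch by an operator that deletes sites. Section~\ref{subsec:walls} shows that deletions create walls. Section~\ref{subsec:local} treats the local terms, and Section~\ref{subsec:sum} combines these steps.

\subsection{Volumes of concave chains}\label{subsec:chains}
For $t\in S\subseteq X$, let $h_t^S$ be the function on $[0,1]$ that is affine between consecutive points of $S\cup\{0,1\}$, equals $1$ at $t$, and vanishes at the other points of this set. For an arch $a$ and a function $f$ on sets of sites, put
\[
(D_af)(S)=\sum_{z\in X}\mu_z(a)\sum_{t\in S}h_t^S(z)\,f(S\setminus\{t\}).
\]
The operator $D_a$ is nilpotent and has nonnegative entries. For $0\leq i\leq|S|$, let $\lambda_i(S)$ be the product of the numbers $1/s$ over the $i$ smallest elements $s$ of $S$ and of the numbers $1/(1-s)$ over the others. For all other integers $i$, put $\lambda_i(S)=0$.

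\begin{lemma}\label{lem:chains}
Let $c$ be a nonnegative concave function and let $a$ be an arch.
\begin{enumerate}
\item[(i)] The volume $p_S(c)$ is a polynomial in $c|_S$. If $f(S)=p_S(c)$, then $p_S(a+c)=(e^{D_a}f)(S)$.
\item[(ii)] Let $E\subseteq X$, and let $f(R)=p_{R\cup E}(c)$ for $R\subseteq X\setminus E$. Then $p_{R\cup E}(a+c)\geq(e^{D_a}f)(R)$.
\item[(iii)] For affine $\ell\geq0$ we have
$\displaystyle p_S(\ell)=\sum_{i=0}^{|S|}\lambda_i(S)\,\frac{\ell(0)^i}{i!}\,\frac{\ell(1)^{|S|-i}}{(|S|-i)!}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $t\in S$ and $\tau\geq0$, and consider the polytope that defines $p_S(c+\tau g_t)$. Its part with $\kappa_t\geq\tau$ is a translate of the polytope that defines $p_S(c)$. Slicing the remaining part by the value of $\kappa_t$ gives
\[
p_S(c+\tau g_t)=p_S(c)+\int_0^\tau p_{S\setminus\{t\}}(c+\sigma g_t)\,d\sigma .
\]
On $S$, the function $c$ is a nonnegative combination of the $g_t$ with $t\in S$. So, by induction on $|S|$, the volume $p_S$ is a polynomial, and its derivative in the direction $g_t$ is $p_{S\setminus\{t\}}$. For $s\in S$, the function $z\mapsto g_z(s)=g_s(z)$ is affine between consecutive points of $S\cup\{0,1\}$. Hence $g_z=\sum_{t\in S}h_t^S(z)g_t$ on $S$, and the derivative of $p_S$ at $c$ in the direction $g_z$ is
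\begin{equation}\label{eq:H}
H(z)=\sum_{t\in S}h_t^S(z)\,p_{S\setminus\{t\}}(c)=\sum_{s\in S}\frac{\partial p_S}{\partial c(s)}\,g_s(z).
\end{equation}
Thus $f_\tau(S)=p_S(c+\tau a)$ satisfies $f_\tau'=D_af_\tau$, which proves (i).

(ii) Raising one of the bounds $c(s)$ enlarges the polytope. So the partial derivatives in \eqref{eq:H} are nonnegative in the interior of the cone of admissible vectors $c|_S$, and by continuity on all of it. Therefore $H$ is an arch, and it lies above its interpolant $\sum_{t\in R}H(t)h_t^R$ for every $R\subseteq S$. Take $S=R\cup E$, and replace $c$ by $c+\tau a$. We find that $f_\tau(R)=p_{R\cup E}(c+\tau a)$ satisfies $f_\tau'\geq D_af_\tau$. As $e^{(1-\tau)D_a}$ has nonnegative entries, $e^{(1-\tau)D_a}f_\tau$ is nondecreasing on $0\leq\tau\leq1$.

(iii) On $S$ we have $1-x=g_s(x)/s$ for $s=\min S$, and $x=g_s(x)/(1-s)$ for $s=\max S$. So differentiating in $\ell(0)$ deletes the smallest site $s$ and produces the factor $1/s$. Differentiating in $\ell(1)$ deletes the largest site $s$ and produces the factor $1/(1-s)$. Since $p_\varnothing=1$ and $p_S(0)=0$ for $S\neq\varnothing$, the claim is Taylor's formula.
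\end{proof}

For disjoint $R,Q\subseteq X$, put $\beta(R,Q)=\int p_R(\ell)p_Q(\ell')\,d\ell$. With $m=|R|+|Q|$, part (iii) and the beta integral give
\begin{equation}\label{eq:beta}
\beta(R,Q)=\sum_{k=0}^m\frac{w_0^{k+1}\,w_1^{m-k+1}}{(k+1)!\,(m-k+1)!}\ \sum_{i\in\Z}\lambda_i(R)\lambda_{k-i}(Q)>0 .
\end{equation}

\subsection{Construction of the walls}\label{subsec:walls}
For $Y\subseteq X$, let $\KK(Y)$ be the cone of functions on the subsets of $Y$ that is generated by the functions $R\mapsto J(R+E)$ with $E\subseteq Y$. We call the elements of $E$ \emph{walls}. The generator vanishes exactly when $R$ contains a wall.

\begin{lemma}\label{lem:cone}
Let $f\in\KK(Y)$, $t\in Y$ and $z\in[0,1]$. Then the function $R\mapsto f(R\cup\{t\})\,h_t^{R\cup\{t\}}(z)$ belongs to $\KK(Y\setminus\{t\})$.
\end{lemma}
\begin{proof}
We may assume that $f(R)=J(R+E)$ with $t\notin E$ and, by reflection, that $z\geq t$. Let $r=r(R)$ be the smallest element of $R\cup\{1\}$ that exceeds $t$. The function in question is
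\[
\gamma_{E,z}(R)=J(R+E+t)\,\frac{(r-z)_+}{r-t}.
\]
It is affine in $z$ between consecutive points of $Y\cup\{1\}$, so we may assume that $z\in Y\cup\{1\}$. Clearly $\gamma_{E,1}=0$.

\emph{The case $z=t$.} Let $s<t<s'$ be the neighbours of $t$ in $Y\cup\{0,1\}$. Put $\Delta=s'-s$ and write $t=s+\theta\Delta$. For every multiset $S$ without points in $(s,s')$ we have
\begin{equation}\label{eq:wall}
J(S+t)=\theta(1-\theta)\Delta\,J(S)+(1-\theta)^2J(S+s)+\theta^2J(S+s')+\frac{2\theta(1-\theta)}{\Delta}J(S+s+s').
\end{equation}
To see this, let $s-\xi$ and $s'+\eta$ be the neighbours of $t$ in $S\cup\{0,1\}$. After the common gaps are factored out, \eqref{eq:wall} is the identity
\begin{multline*}
(\xi+\theta\Delta)\bigl(\eta+(1-\theta)\Delta\bigr)
=\theta(1-\theta)\Delta(\xi+\eta+\Delta)+(1-\theta)^2\xi(\eta+\Delta)\\
+\theta^2(\xi+\Delta)\eta+2\theta(1-\theta)\xi\eta .
\end{multline*}
Take $S=R+E$ in \eqref{eq:wall}. A term in which an added point $s$ or $s'$ lies in $E\cup\{0,1\}$ vanishes identically, and the other terms are positive multiples of generators. Hence $\gamma_{E,t}\in\KK(Y\setminus\{t\})$ for every $E$.

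\emph{The case $z\in Y$, $z>t$.} We use downward induction on $z$, for all $E$ at once. Let $e$ be the largest element of $E\cup\{t\}$ that is at most $z$. Let $z^+$ and $e^+$ be the smallest elements exceeding $z$ of $Y\cup\{1\}$ and of $E\cup\{1\}$, respectively. Put $\tilde E=E\cup(Y\cap(t,z])$, and write $e=\vartheta t+(1-\vartheta)z^+$, so that $0\leq\vartheta\leq1$. We claim that, for some constant $c>0$,
\begin{equation}\label{eq:push}
\gamma_{E,z}=c\,\vartheta\,\gamma_{\tilde E,t}+c\,(1-\vartheta)\,\gamma_{\tilde E,z^+}+\frac{z-e}{e^+-e}\,\gamma_{E,e^+}.
\end{equation}
As $z^+,e^+>z$, this completes the induction.

Both sides of \eqref{eq:push} vanish if $R$ meets $E$ or if $r\leq z$. Otherwise $r\geq z^+$; put $y=\min(r,e^+)$. The lists that define $J(R+E+t)$ and $J(R+\tilde E+t)$ differ only in $(t,z]$, where $R$ has no points. So $J(R+E+t)=J^*\cdot(y-e)$ and $c\,J(R+\tilde E+t)=J^*\cdot(y-z)$, with a common factor $J^*=J^*(R)$ and with $c>0$ independent of $R$. Now
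\[
(y-e)(r-z)=(y-z)\bigl(\vartheta(r-t)+(1-\vartheta)(r-z^+)\bigr)+(z-e)(r-y),
\]
because the expression in the large parentheses is $r-e$. Moreover $r-y=(r-e^+)_+$, and $y=e^+$ whenever this is nonzero. Multiplying by $J^*/(r-t)$ gives \eqref{eq:push}.
\end{proof}

For disjoint $Y,E\subseteq X$ and a function $f$ on pairs of disjoint subsets of $Y$, put
\[
\langle f(R,Q)\rangle_{Y,E}=\sum_{R\sqcup Q=Y}J(R+E)\,J(Q+E)\,f(R,Q).
\]
The weights in this sum are symmetric in $R$ and $Q$. On functions of $(R,Q)$, the operator $D_a$ acts on the variable $R$, with $Q$ held fixed.

\begin{lemma}\label{lem:expand}
Let $Y,E\subseteq X$ be disjoint and let $a$ be an arch. There are numbers $c(T,F)\geq0$, indexed by the pairs of disjoint subsets of $Y$, such that every $f$ satisfies
\[
\langle(e^{D_a}f)(R,Q)\rangle_{Y,E}=\sum_{T,F}c(T,F)\,\langle f(R,Q\cup F)\rangle_{Y\setminus(T\cup F),\,E\cup F}.
\]
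For $Y=X$ they can be chosen so that $c(\{t\},\{e\})\geq c_0\,\mu_t(a)$ whenever $t$ and $e$ are adjacent sites, where $c_0>0$ depends only on $X$.
\end{lemma}
\begin{proof}
The number $(e^{D_a}f)(R,Q)$ is the sum of the terms
\[
\frac1{k!}\prod_{j=1}^k\mu_{z_j}(a)\,h_{t_j}^{R\setminus\{t_1,\ldots,t_{j-1}\}}(z_j)\cdot f(R\setminus T,Q),
\]
where $k\geq0$, $z_1,\ldots,z_k\in X$, the sites $t_1,\ldots,t_k\in R$ are distinct, and $T=\{t_1,\ldots,t_k\}$. Fix the two sequences. Multiply the coefficient of $f$ by $J(R+E)$, and regard the result as a function of $R'=R\setminus T$, defined by the same formula for all $R'\subseteq(Y\cup E)\setminus T$. By $k$ applications of Lemma~\ref{lem:cone}, it lies in $\KK((Y\cup E)\setminus T)$. It vanishes at $R'=\{e\}$ for each $e\in E$, so each generator that occurs in it has all of $E$ among its walls. It is therefore a nonnegative combination of the functions $J(R'+E+F)$ with $F\subseteq Y\setminus T$.

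Add these combinations over all sequences, multiply by $J(Q+E)f(R',Q)$, and sum over the colourings $R'\sqcup Q=Y\setminus T$. A term with $F\not\subseteq Q$ vanishes, and writing $Q=Q'\cup F$ gives the formula. For the last assertion, use the term with $k=1$ and $z_1=t_1=t$, together with \eqref{eq:wall}.
\end{proof}

\subsection{The local terms}\label{subsec:local}
For pairwise disjoint $Y,E,F\subseteq X$, define the \emph{local term}
\[
\delta(Y;E,F)=\bigl\langle\beta(R\cup E,\,Q\cup F)-\beta(R,\,Q\cup E\cup F)\bigr\rangle_{Y,\,E\cup F}.
\]
It compares two families of walls of opposite colours with the same two families in one colour. Put $W=E\cup F$. A \emph{matching} is a set $M$ of disjoint pairs of elements of $Y$, each pair being consecutive in $Y\cup W$. Let $\chi_M$ be the indicator function of the colourings of $Y$ in which every pair of $M$ has both colours.

\begin{lemma}\label{lem:pairs}
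As a function of the colouring $R\sqcup Q=Y$, the weight $J(R+W)J(Q+W)$ is a nonnegative combination of the functions $\chi_M$.
\end{lemma}
\begin{proof}
The weight factors over the intervals between consecutive points of $W\cup\{0,1\}$. Consider one such interval $[y_0,y_{k+1}]$, and let $y_1<\cdots<y_k$ be the elements of $Y$ in it. Put $d_j=y_{j+1}-y_j$. For $0\leq j\leq k$ and each colour, form the list consisting of $y_j$, the points of that colour among $y_{j+1},\ldots,y_k$, and $y_{k+1}$. Let $\Phi_j$ be the product of all gaps of these two lists. For $j\geq1$, let $\Psi_j$ be the same product without the first gap of the colour opposite to that of $y_j$. Our factor is $\Phi_0$.

We have $\Phi_k=d_k^2$ and $\Psi_k=d_k$. For $j<k$, splitting at $y_{j+1}$ the gap that passes over this point gives
\[
\Phi_j=d_j\Phi_{j+1}+d_j^2\Psi_{j+1},\qquad
\Psi_j=d_j\Psi_{j+1}+\chi_{\{\{y_j,y_{j+1}\}\}}\,\Phi_{j+1}.
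\]
By downward induction, $\Phi_j$ is a nonnegative combination of functions $\chi_M$ with $M$ supported on $y_{j+1},\ldots,y_k$, and $\Psi_j$ is one with $M$ supported on $y_j,\ldots,y_k$.
\end{proof}

\begin{lemma}\label{lem:local}
Every local term $\delta(Y;E,F)$ is nonnegative.
\end{lemma}
\begin{proof}
We may assume that $W\neq\varnothing$. Write $Y\cup W=\{y_1<\cdots<y_m\}$. Fix a matching $M$ and an integer $k$ with $0\leq k\leq m$. For $G\subseteq W$, put
\[
N(G)=\sum_{R\sqcup Q=Y}\chi_M(R,Q)\sum_{i\in\Z}\lambda_i(R\cup G)\,\lambda_{k-i}\bigl(Q\cup(W\setminus G)\bigr).
\]
By \eqref{eq:beta} and Lemma~\ref{lem:pairs}, it suffices to prove that $N(E)\geq N(\varnothing)$. Exchanging the colours shows that $N(G)=N(W\setminus G)$. So it suffices to prove
\begin{equation}\label{eq:submod}
N(E)\,N(F)\geq N(W)\,N(\varnothing).
\end{equation}

\emph{A sum over paths.} To a term of $N(G)$ attach the path $i_0,\ldots,i_m$, where $i_0=i$, $i_t=i_{t-1}-1$ if $y_t\in R\cup G$, and $i_t=i_{t-1}$ otherwise. The product of the two factors $\lambda$ is nonzero exactly when $0\leq i_0\leq k$ and $k-m\leq i_m\leq0$. In that case $k$ sites $y$ carry the factor $1/y$, and exactly $(i_t)_++(k-t-i_t)_+$ of them lie to the right of $y_t$. The numbers $q_t=(1-y_t)/y_t$ decrease with $t$. Put
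\[
\omega_t(i)=(q_{t+1}/q_t)^{\,i_++(k-t-i)_+}\qquad(1\leq t\leq m-1),
\]
and let $\omega_0$ and $\omega_m$ be the indicator functions of $[0,k]$ and $[k-m,0]$. Up to the positive factor $q_1^k/\prod_t(1-y_t)$, which we drop, $N(G)$ is the sum of $\prod_{t=0}^m\omega_t(i_t)$ over all paths allowed by $G$ and $M$.

The sequences $\omega_1,\ldots,\omega_{m-1}$ are positive, log-concave and at most $1$. Replace each of the two indicator functions by $\varepsilon^{\operatorname{dist}(i)}$, where $0<\varepsilon<1$ and $\operatorname{dist}(i)$ is the distance from $i$ to the interval in question. Now all $\omega_t$ are positive and log-concave, all sums converge, and $N>0$. It is enough to prove \eqref{eq:submod} for these weights and let $\varepsilon\to0$.

\emph{Changing the colours of two walls.} A path is built from three kinds of steps, with multiplications by the $\omega_t$ between them:
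\begin{itemize}
\item at a wall, it descends by a prescribed amount, $0$ or $1$;
\item at an unmatched element of $Y$, it descends by $0$ or $1$ freely;
\item at a pair $\{y_t,y_{t+1}\}\in M$, it goes from $i$ to $i-1$ with the log-concave weight $\omega_t(i)+\omega_t(i-1)$.
\end{itemize}
Fix walls $y_u,y_v$ with $u<v$, and fix the colours of all other walls. Let $f(i)$ be the total weight of the initial parts $i_0,\ldots,i_{u-1}$ ending at $i$. Let $g(i)$ be the total weight of the final parts $i_v,\ldots,i_m$ starting at $i$. Let $\Theta(i,i')$ be the total weight of the middle parts with $i_u=i$ and $i_{v-1}=i'$. By (F5), the sequences $f$ and $g$ are positive and log-concave. The matrix $\Theta$ is a product of positive diagonal matrices, shifts, and sums of the identity and a shift, so its $2\times2$ minors are nonnegative.

If the path descends by $\sigma$ at $y_u$ and by $\sigma'$ at $y_v$, then $N$ takes the value
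\[
N_{\sigma\sigma'}=\sum_{i,i'}f(i+\sigma)\,\Theta(i,i')\,g(i'-\sigma')\qquad(\sigma,\sigma'\in\{0,1\}).
\]
For $i<j$, log-concavity gives
\[
f(i)f(j+1)-f(j)f(i+1)\leq0,\qquad g(i)g(j-1)-g(i-1)g(j)\geq0 .
\]
The Cauchy--Binet formula therefore yields $N_{00}N_{11}\leq N_{01}N_{10}$. Thus the ratio $N(G\cup\{y\})/N(G)$, for $y\in W\setminus G$, does not increase when $G$ is enlarged. Adding the elements of $E$ one at a time, starting once from $\varnothing$ and once from $F$, gives $N(E)/N(\varnothing)\geq N(W)/N(F)$. This is \eqref{eq:submod}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:switch}}\label{subsec:sum}
\begin{proof}
\emph{The walls of the roof.} Apply Lemma~\ref{lem:chains}(i) and Lemma~\ref{lem:expand} to the arch $a$ in \eqref{eq:V}. With $Y=X\setminus(T\cup E)$ and the same coefficients $c(T,E)\geq0$ in both lines,
\begin{align*}
V(a,b)&=\sum_{T,E}c(T,E)\,\Bigl\langle\int p_R(\ell)\,p_{Q\cup E}(b+\ell')\,d\ell\Bigr\rangle_{Y,E},\\
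V(a+b,0)&=\sum_{T,E}c(T,E)\,\Bigl\langle\int p_R(b+\ell)\,p_{Q\cup E}(\ell')\,d\ell\Bigr\rangle_{Y,E}.
\end{align*}

\emph{The walls of the floor.} Fix $T$ and $E$, and put $f_1(R,Q)=\beta(R\cup E,Q)$ and $f_2(R,Q)=\beta(R,Q\cup E)$. By Lemma~\ref{lem:chains}(i), the second bracket equals $\langle e^{D_b}f_2\rangle_{Y,E}$. In the first bracket, exchange $R$ with $Q$ and $\ell$ with $\ell'$. It becomes
\begin{equation}\label{eq:ignore}
\Bigl\langle\int p_{R\cup E}(b+\ell)\,p_Q(\ell')\,d\ell\Bigr\rangle_{Y,E}\ \geq\ \langle e^{D_b}f_1\rangle_{Y,E},
\end{equation}
where the inequality holds for each colouring separately, by Lemma~\ref{lem:chains}(ii). Lemma~\ref{lem:expand}, now applied to $b$, gives coefficients $c'(T',F)\geq0$ with
\[
\langle e^{D_b}(f_1-f_2)\rangle_{Y,E}=\sum_{T',F}c'(T',F)\ \delta\bigl(Y\setminus(T'\cup F);E,F\bigr).
\]
This is nonnegative by Lemma~\ref{lem:local}. So every pair $(T,E)$ makes a nonnegative contribution to $V(a,b)-V(a+b,0)$.

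\emph{The gap.} Choose a site $t$ with $\mu_t(a)\geq|a|/|X|$ and a site $e$ adjacent to it. Take $T=\{t\}$ and $E=\{e\}$, so that $c(T,E)\geq c_0|a|/|X|$. Since $p_{\{e\}}(b+\ell)-p_{\{e\}}(\ell)=b(e)/J(\{e\})$, the colouring with $R=\varnothing$ contributes
\[
J(X\setminus\{t\})\,\beta(\varnothing,X\setminus\{t,e\})\,b(e)
\]
to the difference of the two sides of \eqref{eq:ignore}. Finally, $b(e)\geq|b|\min_{z\in X}g_z(e)$. The theorem follows.
\end{proof}

\section{The upper bound}\label{sec:upper}
We return to an arbitrary dimension $d\geq2$.

\begin{theorem}\label{thm:steiner}
For every convex body $K$, every vertical direction and every $\uu$ as in Section~\ref{sec:switch}, we have $V_\uu(K)\leq V_\uu(K^{\mathrm s})$.
\end{theorem}

\begin{lemma}\label{lem:mixed}
The function $\Gamma(A,A')$ is log-concave under Minkowski combinations of the pair $(A,A')$.
\end{lemma}
\begin{proof}
Let $m=|I|$. For $m=0$ we have $\Gamma=1$, so let $m\geq1$. Let $\mathbf e_i$ be the unit vectors of $\R^I$, and consider the squares $Z_i=[0,\mathbf e_i]\times[0,\mathbf e_i]$ in $\R^I\times\R^I$. For $t_i\geq0$,
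\[
A\times A'+\sum_it_iZ_i=\Bigl(A+\sum_it_i[0,\mathbf e_i]\Bigr)\times\Bigl(A'+\sum_it_i[0,\mathbf e_i]\Bigr).
\]
Adding $t_i[0,\mathbf e_i]$ to a convex set increases its volume by $t_i$ times the volume of its projection along $\mathbf e_i$. Hence the first factor on the right has volume $\sum_S\vol(\pi_SA)\prod_{i\notin S}t_i$, and similarly for the second. The coefficient of $\prod_{i\in I}t_i$ in the product of these two volumes is $\Gamma(A,A')$. Expanding the volume of the left side in mixed volumes, we obtain
\[
\Gamma(A,A')=\frac{(2m)!}{m!}\,\MV\bigl((A\times A')[m],\,(Z_i)_{i\in I}\bigr).
\]
By (F1), $\Gamma^{1/m}$ is concave, so $\Gamma$ is log-concave.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
For $0\leq\tau\leq1$, let $K_\tau$ be the body with the convex floor $L_\tau=(1-\tau)L-\tau U$ and the concave roof $U_\tau=(1-\tau)U-\tau L$. Then $K_0=K$ and $K_{1/2}=K^{\mathrm s}$, while $K_1$ is the mirror image of $K$.

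The pairs $(\tau,y)$ with $L_\tau(u_i)\leq y_i\leq U_\tau(u_i)$ for $i\in O$ form a convex set. At a convex combination of two such pairs, the set $A(y,U_\tau)$ contains the corresponding Minkowski combination of the two sets, as one sees by combining the functions $\varphi$. The same is true of $A'(y,L_\tau)$. Since $\Gamma$ is monotone under inclusion, Lemma~\ref{lem:mixed} shows that $\Gamma(A(y,U_\tau),A'(y,L_\tau))$ is log-concave in $(\tau,y)$. By Lemma~\ref{lem:split} and (F2), $V_\uu(K_\tau)$ is log-concave in $\tau$. Therefore
\[
V_\uu(K^{\mathrm s})^2\geq V_\uu(K_0)\,V_\uu(K_1)=V_\uu(K)^2.\qedhere
\]
\end{proof}

\section{Strictness and the equality cases}\label{sec:equality}
\begin{proposition}\label{prop:triangle}
Let $n\geq4$. If a planar convex body $K$ is not a triangle, then $P_n(K^\downarrow)<P_n(K)$ for some vertical direction.
\end{proposition}
\begin{proof}
The body $K$ has at least four extreme points. Take a diagonal of the quadrilateral spanned by four of them to be vertical. Its abscissa $x_*$ lies in $\inter B$, and its endpoints are $(x_*,L(x_*))$ and $(x_*,U(x_*))$. As these are extreme points, neither $L$ nor $U$ is affine near $x_*$. If $\min_iu_i<x_*<\max_iu_i$, then the arches $a$ and $b$ are nonzero, hence positive on $(0,1)$, and so $|a|\,|b|>0$. By Theorem~\ref{thm:switch}, $V_\uu(K)\geq V_\uu(K^\downarrow)$ for all $\uu$, with strict inequality on a set of positive measure. Now apply \eqref{eq:fubini}.
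\end{proof}

\begin{proposition}\label{prop:ellipsoid}
Let $d\geq2$ and $n\geq d+2$. If $L+U$ is not affine on $\inter B$, then $P_n(K)<P_n(K^{\mathrm s})$.
\end{proposition}
\begin{proof}
By \eqref{eq:fubini}, Theorem~\ref{thm:steiner} and continuity in $\uu$, it suffices to find one $\uu$ with $V_\uu(K)\neq V_\uu(K^{\mathrm s})$.

\emph{The case $d\geq3$.} Here Groemer's argument \cite{Groemer} applies. Suppose that there is no such $\uu$. Take $\uu$ with $u_1,\ldots,u_{n-1}$ in convex position and $u_n$ in the interior of their convex hull. Let $\Lambda(y)$ be the length of the vertical chord over $u_n$ of $\conv\{(u_i,y_i):i<n\}$. This is a maximum of linear forms minus the minimum of the same forms, so it is convex and even. Let $v_i=\frac12(L+U)(u_i)$ for $i<n$, and let $\Pi=\prod_{i<n}[-w(u_i)/2,w(u_i)/2]$. Convex position fails exactly when the last point lies on the chord. Hence
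\[
0=V_\uu(K^{\mathrm s})-V_\uu(K)=\frac12\int_\Pi\bigl(\Lambda(y+v)+\Lambda(y-v)-2\Lambda(y)\bigr)\,dy .
\]
The integrand is continuous and nonnegative, and its value at $y=0$ gives $\Lambda(v)=0$. So $L+U$ agrees with an affine function at $u_1,\ldots,u_{n-1}$. As $n-2\geq d$, the points $u_2,\ldots,u_{n-1}$ determine this function, and moving $u_1$ shows that $L+U$ is affine near $u_1$. Every point of $\inter B$ can serve as $u_1$. Thus $L+U$ is affine, a contradiction.

\emph{The case $d=2$.} Let $X$ consist of the points $j/(n-1)$ with $1\leq j\leq n-2$. Put $\sigma=\mu(a)+\mu(b)$ and $\nu=\mu(a)-\mu(b)$ in $\R^X$. By Lemma~\ref{lem:chains}(i), $V(a,b)$ is a polynomial in $(\sigma,\nu,w_0,w_1)$, and it is even in $\nu$. So
\begin{equation}\label{eq:quadratic}
V\Bigl(\frac{a+b}2,\frac{a+b}2\Bigr)-V(a,b)=\sum_{s,t\in X}q_{st}\,\nu_s\nu_t ,
\end{equation}
where $q_{st}=q_{ts}$ are polynomials in $(\sigma,\nu,w_0,w_1)$. For $a=\varepsilon g_s$ and $b=\varepsilon g_t$, this gives
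\[
V(a,b)-V(a+b,0)=4\varepsilon^2q_{st}(0,0,w_0,w_1)+o(\varepsilon^2).
\]
By Theorem~\ref{thm:switch}, it follows that $q_{st}(0,0,w_0,w_1)>0$ for all $s,t\in X$ and all $w_0,w_1>0$.

Let $m_+-m_-$ be the Jordan decomposition of the distributional derivative $-(L+U)''$ on $\inter B$. After reflecting $K$, we may assume that $m_+\neq0$. Choose $x$ as in (F4), and let $\uu$ consist of $n$ equally spaced abscissas from $x-\rho$ to $x+\rho$. As $\rho\to0$, we have $\sigma,\nu\to0$ and $w_0,w_1\to w(x)>0$.

A continuous arch satisfies $a=\int g_z\,d(-a'')(z)$, and $g_z=\sum_th_t^X(z)g_t$ on $X$. Therefore $\nu=\nu^+-\nu^-$, where $\nu_t^\pm=2\rho\int h_t\,dm_\pm$ and $h_t$ is $h_t^X$ transported to $I_\rho$. The function $\sum_th_t$ is an average of indicator functions of intervals $I_{\rho'}$ with $0<\rho'\leq\rho$. So $\nu^+\neq0$ and $\|\nu^-\|_1=o(\|\nu^+\|_1)$. The vector $\nu^+$ is nonnegative and every $q_{st}$ has a positive limit. Hence \eqref{eq:quadratic} is positive for small $\rho$.
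\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
The minimum and the maximum of $P_n$ are attained (Section~\ref{sec:defs}).

(a) By Proposition~\ref{prop:triangle}, every planar minimizer is a triangle. All triangles are affinely equivalent, and their common value is given by Valtr's formula \cite{Valtr}.

(b) Let $K$ be a maximizer. By Proposition~\ref{prop:ellipsoid}, the function $L+U$ is affine for every vertical direction, so $K$ is an ellipsoid by (F3). Every ellipsoid is an affine image of a ball.
\end{proof}

\end{document}
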